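\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lema}{Lemma}
\newtheorem{prop}[lema]{Proposition}
\newtheorem{cor}[lema]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathfrak B}
\newcommand{\D}{\mathfrak D}
\newcommand{\fM}{\mathsf M}
\newcommand{\fL}{\mathsf L}
\newcommand{\fJ}{\mathsf J}
\newcommand{\fN}{\mathsf N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\tG}{\widetilde G}
\newcommand{\tH}{\widetilde H}
\newcommand{\ot}{\otimes}
\newcommand{\xtop}{x_{top}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
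\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coker}{coker}

\title{The Loewy series of Verma modules\\ for quantum groups at non-abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\D$ be the Drinfeld double of the bosonization of a finite-dimensional Nichols algebra over a finite group, in characteristic zero. Pogorelsky and Vay showed that a Verma module over $\D$ has simple head and simple socle. We determine its whole Loewy series. The radical, socle and Jantzen filtrations coincide. Their length is one plus the order of vanishing at $1$ of an explicit polynomial, which depends only on the weight and on the character of the Nichols algebra. The multiplicities in the layers, and the characters of all simple modules, are given by a formula of Kazhdan--Lusztig type in the intersection cohomology of configuration spaces. We also deduce that the Hilbert series of every such Nichols algebra is a product of cyclotomic polynomials.
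\end{abstract}

\section{Introduction}

Let $G$ be a finite group and $V$ a Yetter--Drinfeld module over $G$ whose Nichols algebra $\B=\B(V)$ is finite-dimensional, over an algebraically closed field of characteristic zero. Pogorelsky and Vay \cite{PV} studied the Drinfeld double $\D$ of the bosonization of $\B$ under the name \emph{quantum group at a non-abelian group}. Its \emph{weights} are the simple modules over the double $\D(G)$, and each weight $\lambda$ induces a Verma module $\fM(\lambda)$. Their main theorem says that $\fM(\lambda)$ has a simple head $\fL(\lambda)$ and a simple socle, and that either of these parametrizes the simple $\D$-modules. It thus identifies the first and the last layer of $\fM(\lambda)$. Here we find out how many layers there are and what they contain.

The model is a Verma module over a complex semisimple Lie algebra, about which the following is known.
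\begin{enumerate}
\item[(a)] Its head and its socle are simple.
\item[(b)] A closed formula in the highest weight decides whether it is simple.
\item[(c)] Its radical, socle and Jantzen filtrations coincide \cite{Ba,BB,Ir}.
\item[(d)] The multiplicities in its layers are governed by Kazhdan--Lusztig polynomials, that is, by intersection cohomology \cite{BB}.
\end{enumerate}

For Drinfeld doubles, the classification of simple modules by highest weights holds well beyond the setting of \cite{PV}; see \cite{HN,KR,BT} and the survey \cite{Va}. Much less is known about (b)--(d). Heckenberger and Yamane \cite{HY} proved (b) for abelian $G$. For non-abelian $G$, the criteria in \cite{PV,Wo} require a computation inside each Verma module. Analogues of (c) and (d) hold for Frobenius kernels in large characteristic \cite{AnK,AK}, where they rest on Lusztig's conjecture and on the affine Weyl group. When $V$ is simple there is no comparable Weyl group to use. Vay \cite[Question 5.4]{Va} asked for the graded characters of the simple $\D$-modules. Over non-abelian groups they have been found case by case: for the $12$-dimensional Fomin--Kirillov algebra \cite{PV}, for dihedral groups \cite{GV} and, by computer, for the $72$-dimensional Nichols algebra of the tetrahedron \cite{FG}.

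We prove (b), (c) and (d) for every $G$, every $V$ as above and every weight. Let $\kappa$ be the automorphism of $\B$ that acts as $a^{-1}$ on the homogeneous component $V[a]$, for each $a\in G$. A weight $\lambda=M(g,\varrho)$ is given by an element $g\in G$ and an irreducible representation $\varrho$ of its centralizer $C_g$. We attach to it the polynomial
\begin{equation}\label{eq:f}
f_\lambda(t)=\frac1{\dim\varrho}\sum_{n\ge0}\ \sum_{h\in C_g}\tr\varrho(h)\,\tr\bigl(g\kappa\mid\B^n[h]\bigr)\,t^n .
\end{equation}
Its constant term is $1$. Let $d_\lambda$ be its order of vanishing at $t=1$. Our main result, Theorem \ref{thm:main}, is that \emph{$\fM(\lambda)$ is rigid of Loewy length $d_\lambda+1$}. More precisely, if $\fJ^\bullet$ is its Jantzen filtration, then
\[
\rad^k\fM(\lambda)=\fJ^k=\soc^{\,d_\lambda+1-k}\fM(\lambda),\qquad 0\le k\le d_\lambda+1 .
\]
In particular, $\fM(\lambda)$ is simple if and only if $f_\lambda(1)\neq0$.

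Theorem \ref{thm:KL} describes the layers. The braiding turns $\Hom_{\D(G)}(\nu,V^{\ot n}\ot\lambda)$ into a local system on the space of configurations of $n$ points in $\C^\times$. The intersection cohomology groups of these local systems play the role of the Kazhdan--Lusztig polynomials. The matrix of their Poincar\'e series is, up to signs, inverse to the matrix of multiplicities in the layers. This answers Vay's question in geometric terms. We do not know a combinatorial recursion for these series, such as the Hecke algebra provides in Lie theory.

Formula \eqref{eq:f} comes from a braided form of Radford's trace formula \cite{Ra}. The rest of the proof follows the strategy of Beilinson and Bernstein \cite{BB}, including their use of pointwise purity, with symmetric products of $\C$ in place of the flag variety. The passage to geometry relies on the dictionary of Kapranov and Schechtman \cite{KS1,KS2} between braided bialgebras and perverse sheaves. That dictionary goes back to \cite{BFS} for small quantum groups, and it was combined with weights, for other purposes, in \cite{Ch}. To apply it to modules we realize them inside a larger braided Hopf algebra, as is done in \cite{AHS}. The ungraded Euler characteristic in Theorem \ref{thm:KL} is close to what \cite{KS1} already gives. The new content is the identification of the Loewy layers.

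\subsection{Some consequences}
The zeros of $f_\lambda$ are roots of unity. It follows that the Hilbert series of $\B$ is a product of cyclotomic polynomials, Theorem \ref{thm:cyc}. This had been observed in the known examples and explained in special cases \cite{HLV,LL}; we know of no earlier general proof.

For abelian $G$ we obtain the Loewy length of every Verma module as a count of roots, for all finite-dimensional Nichols algebras of diagonal type over $G$. For the Fomin--Kirillov algebras of dimensions $576$ and $8294400$, the Verma modules of trivial weight are rigid of lengths $5$ and $9$. These examples are in Section \ref{sec:appl}, where we also compare our formulas with the computations of \cite{PV}.

\section{Preliminaries}

The module $V$ and the weights are defined over $\overline{\mathbb Q}$, and our algebraic statements are invariant under extensions of algebraically closed fields. So we work over $\C$. The group $G$ is allowed to be abelian.

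\subsection{}\label{ss:not}
If $Z$ is a Yetter--Drinfeld module over a group, $Z[g]$ is its component of degree $g$. The braiding is $c(x\ot y)=g\cdot y\ot x$ for $x\in Z[g]$. We write $\Delta(b)=b^{(1)}\ot b^{(2)}$ and $S$ for the comultiplication and antipode of $\B=\bigoplus_{n=0}^{n_{top}}\B^n$. The top component is $\B^{n_{top}}=\C\xtop$. The map $\kappa$ is an automorphism of finite order of the Yetter--Drinfeld module $V$, so it does extend to $\B$. Let $\Lambda$ be the set of weights. If $\lambda=M(g,\varrho)$, then $\lambda[g]$ is the representation $\varrho$ of $C_g$.

We grade $\D$ by putting $V$ in degree $1$, which is opposite to the convention of \cite{PV}. For a graded module $X$, we let $X\langle m\rangle$ be $X$ with its degrees raised by $m$, and we set $\ch X=\sum_n[X_n]z^n$, with coefficients in the Grothendieck group of $\D(G)$. The radical of $X$ is the intersection of the kernels of the graded maps to graded simple modules \cite{GG}. A module is \emph{rigid} if its radical and socle filtrations coincide.

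We use the following from \cite[Theorems 1--3]{PV}. The module $\fM(\lambda)=\B\ot\lambda$ has a unique maximal submodule, which is graded and lies in positive degrees. Every non-zero submodule contains $\xtop\ot\lambda$. The heads $\fL(\lambda)$ are the simple $\D$-modules.

\subsection{}\label{ss:gamma}
In order to deform weights, let $\tG=G\times\langle\gamma\rangle$ with $\gamma$ of infinite order. We let $\gamma$ act trivially on $V$ and give $V[a]$ the degree $a\gamma$. This does not change $\B$. Put $\tH=\B\#\C\tG$.

In Sections \ref{sec:J}--\ref{sec:appl}, an unqualified \emph{module} is a Yetter--Drinfeld module over $\tH$. Equivalently, it is a Yetter--Drinfeld module over $\B$ in ${}^{\tG}_{\tG}\mathcal{YD}$ \cite[\S3.8]{HS}. We write $\delta$ for the coaction of $\tH$ and $x\mapsto x_{[-1]}\ot x_{[0]}$ for that of $\B$. A module $X$ is $\Z$-graded by $X_n=\bigoplus_{g\in G}X[g\gamma^n]$. The central element $\gamma$ acts on $X$ by an automorphism, and the modules on which it acts trivially are the graded $\D$-modules.

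A vector $x$ is \emph{singular} if $x_{[-1]}\ot x_{[0]}=1\ot x$. Let $\Sing X$ be the space of singular vectors. It contains the lowest non-zero component of $X$.

\subsection{}\label{ss:loc}
Let $\Sym^m\C$ be the space of monic polynomials of degree $m$, stratified by the multiplicities of the roots. Its open stratum $\Conf_m$ has as fundamental group the braid group $\mathbb B_m=\langle\sigma_1,\dots,\sigma_{m-1}\rangle$. We denote by $o$ the polynomial with all roots equal to $0$.

The open subset $\Conf_n^\times\subset\Conf_n$ of configurations in $\C^\times$ has fundamental group $\mathbb B_{n,1}=\langle\sigma_1,\dots,\sigma_{n-1},\sigma_n^2\rangle\subset\mathbb B_{n+1}$. For $\lambda,\nu\in\Lambda$, let $\cL_n^{\lambda\nu}$ be the local system on $\Conf_n^\times$ with fibre
\[
\Hom_{\D(G)}(\nu,V^{\ot n}\ot\lambda).
\]
Here $\sigma_i$ acts by $-c$ on the factors $i,i+1$, for $i<n$, and $\sigma_n^2$ acts by $c^2$ on the last two factors.

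The regular $\D(G)$-module has a basis of homogeneous vectors permuted by $G$, so its braiding permutes a basis. Every $\D(G)$-module embeds in a sum of copies of it. Hence braid groups act on tensor powers of finite-dimensional $\D(G)$-modules through finite groups. In particular, $\cL_n^{\lambda\nu}$ has finite monodromy.

\subsection{Bialgebras and perverse sheaves}\label{ss:KS}
Let $\mathbf P$ be the linear braided category generated by a universal graded bialgebra $\mathbf a=(\mathbf a_i)_{i\ge0}$ with $\mathbf a_0=\mathbf 1$. Its objects are the products $\mathbf a_{\alpha_1}\ot\cdots\ot\mathbf a_{\alpha_r}$, indexed by the compositions $\alpha$. Its morphisms are generated by multiplications, comultiplications and braidings. Let $\mathbf P_m$ be the full subcategory on the compositions of $m$. Any connected graded bialgebra $A$ in a braided category defines a functor $\alpha\mapsto A_{\alpha_1}\ot\cdots\ot A_{\alpha_r}$ on $\mathbf P_m$.

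Kapranov and Schechtman \cite[Theorem 1.3]{KS2} construct an equivalence $E\mapsto\cE$. It goes from the linear functors from $\mathbf P_m$ to finite-dimensional vector spaces, to the perverse sheaves on $\Sym^m\C$ that are smooth along the strata. The sheaf $\cE$ is given by an explicit Cousin complex \cite{KS1,KS3}, and it has the following properties, naturally in $E$.
\begin{enumerate}
\item[(K1)] The restriction of $\cE$ to $\Conf_m$ is the local system, placed in degree $-m$, with fibre $E(1,\dots,1)$, on which $\sigma_i$ acts by minus the braiding.
\item[(K2)] The stalk $\cE_o$ is the bar complex
\[
E(1,\dots,1)\longrightarrow\cdots\longrightarrow\bigoplus_{p+q=m}E(p,q)\longrightarrow E(m).
\]
The compositions with $r$ parts sit in degree $-r$, and the differential is the alternating sum of the multiplications.
\end{enumerate}
We apply (K1) and (K2) only to direct summands of functors defined by bialgebras, which is the case treated in \cite[\S\S3.3, 4.2]{KS1}. The opposite convention for orienting braids amounts to complex conjugation and does not affect what follows.

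\subsection{Hodge weights}\label{ss:W}
We use Saito's mixed Hodge modules \cite{Sa}, with weight filtration $W_\bullet$. A local system with finite monodromy is a direct summand of the complexification of a rational one with finite monodromy. The latter is a polarizable variation of Hodge structure of type $(0,0)$. The projector is a linear combination of rational endomorphisms, so it respects the weight filtration of any object constructed functorially from the local system. We use Hodge weights with complex coefficients in this sense. We need three facts.
\begin{enumerate}
\item[(W1)] The intermediate extension of a local system with finite monodromy on a variety of dimension $w$ is pure of Hodge weight $w$. A pure object is semisimple as a perverse sheaf. Direct image under a finite map is exact, preserves Hodge weights and commutes with intermediate extension.

\item[(W2)] Let $\cE$ be a mixed perverse sheaf on $\Sym^m\C$, smooth along the strata, with Hodge weights in $[a,b]$. Then $H^i(\cE_o)\simeq H^i(\Sym^m\C,\cE)$, and this space has Hodge weights in $[a+i,b+i]$.
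\end{enumerate}
Indeed, scaling the roots preserves the strata and contracts the space to $o$, which gives the isomorphism. The stalk obeys the upper bound and the global cohomology obeys the lower bound.

For the third fact, put $\cO=\C[[s]]$. Let $\cU_k$ be the local system on $\C^\times$ with fibre $\cO/s^k$ and monodromy $1+s$.
\begin{enumerate}
\item[(W3)] Let $r$ be a regular function on a smooth variety $Y$, let $\jmath:\{r\neq0\}\to Y$ be the inclusion, and let $\cF$ be pure of Hodge weight $w$ on $\{r\ne0\}$. For $k\ge1$, the natural surjection
\[
\jmath_!\cF\longrightarrow\coker\bigl(s\mid\jmath_{!*}(\cF\ot r^*\cU_k)\bigr)
\]
has kernel $W_{w-k}\,\jmath_!\cF$.
\end{enumerate}
This kernel is the image in $\jmath_!\cF$ of the kernel of $\jmath_!(\cF\ot r^*\cU_k)\to\jmath_*(\cF\ot r^*\cU_k)$, which is the $k$-th term of the geometric Jantzen filtration. So (W3) is the theorem of Gabber and Beilinson--Bernstein that this filtration is the weight filtration \cite[\S\S4.2, 5.1]{BB}. See \cite[Theorem 3.7]{DV} for Hodge modules.

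\section{The Jantzen filtration}\label{sec:J}

This section is purely algebraic. We define the filtration, compute its length and show that it is self-dual.

\subsection{The Shapovalov map}
Let $U\in{}^{\tG}_{\tG}\mathcal{YD}$ be concentrated in $\Z$-degree $0$. The induced module $\fM(U)=\tH\ot_{\C\tG}U=\B\ot U$ has the coaction
\begin{equation}\label{eq:coact}
\delta(y\ot u)=y_{(1)}u_{(-1)}S_{\tH}(y_{(3)})\ot(y_{(2)}\ot u_{(0)}).
\end{equation}
Any morphism $U\to\Sing X$ extends to a morphism of modules $\fM(U)\to X$. If $U=\lambda$ with $\gamma$ acting trivially, we recover the Verma module.

Let $p:\fM(U)\to U$ be the projection onto degree $0$. The \emph{Shapovalov map}, compare \cite{Wo}, is
\[
\phi:\fM(U)\longrightarrow\B\ot U,\qquad\phi(m)=m_{[-1]}\ot p(m_{[0]}).
\]
It is a morphism in ${}^{\tG}_{\tG}\mathcal{YD}$. It is also a map of $\B$-comodules, the target being cofree.

\begin{lema}\label{le:largest}
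Let $U'$ be a subobject of $U$. Then $\phi^{-1}(\B\ot U')$ is the largest submodule of $\fM(U)$ whose component of degree $0$ lies in $U'$.
\end{lema}

\begin{proof}
This space consists of the $m$ with $\delta(m)\in\tH\ot p^{-1}(U')$, so it is the largest subcomodule of $p^{-1}(U')$. By the Yetter--Drinfeld condition, the $\tH$-span of a subcomodule is a subcomodule. Since $p^{-1}(U')$ is $\tH$-stable, so is its largest subcomodule.
\end{proof}

We set $\fL(U)=\fM(U)/\ker\phi$. This is functorial in $U$ and agrees with $\fL(\lambda)$ for $U=\lambda$. It is generated by $U$ over $\B$. It has no singular vectors of positive degree, because $\phi$ kills such vectors.

Let $R$ be a commutative $\C[t^{\pm1}]$-algebra, and take $U=\lambda\ot R$ with $\gamma$ acting by $t$. We compute $\phi(b\ot u)$ for $b\in\B$ and $u\in\lambda[g]$. Write $\Delta(b)$ as a sum of terms with $b^{(2)}\in\B^i[h]$, where $i$ and $h\in G$ depend on the term. Projecting the middle factor of $b_{(1)}\ot b_{(2)}\ot b_{(3)}$ to $\C\tG$ gives $\sum b^{(1)}h\gamma^i\ot h\gamma^i\ot b^{(2)}$. Moreover, $S_{\tH}(b^{(2)})=(h\gamma^i)^{-1}S(b^{(2)})$. Hence \eqref{eq:coact} yields
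\begin{equation}\label{eq:phi}
\phi(b\ot u)=\sum t^{i}\;b^{(1)}S\bigl(hgh^{-1}\cdot b^{(2)}\bigr)\ot h\cdot u .
\end{equation}
Thus $\phi$ is given by a square matrix of polynomials in $t$, which is the identity at $t=0$. In particular, its determinant is a non-zero polynomial.

Now take $R=\cO$ with $t=1+s$, and put $\fM_\cO=\fM(\lambda\ot\cO)$. The \emph{Jantzen filtration} of $\fM(\lambda)=\fM_\cO/s\fM_\cO$ is
\[
\fJ^k=\fJ^k(\lambda)=\text{the image of }\phi^{-1}(\B\ot\lambda\ot s^k\cO)\text{ in }\fM(\lambda).
\]
By Lemma \ref{le:largest}, it consists of graded submodules, and $\fJ^1$ is the maximal one. If $U_k=\lambda\ot\cO/s^k$, then the definitions give
\begin{equation}\label{eq:quot}
\fM(\lambda)/\fJ^k=\coker\bigl(s\mid\fL(U_k)\bigr),\qquad k\geq1 .
\end{equation}

\subsection{The top degree}
Let $\int:\B\to\C$ be the coefficient of $\xtop$, and write $\Delta(\xtop)=x^{(1)}\ot x^{(2)}$. Define
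\[
\theta:\B\to\B,\qquad\theta(b)=\textstyle\int\bigl(x^{(1)}b\bigr)\,x^{(2)} .
\]

\begin{lema}\label{le:trace}
We have $\theta S=\kappa$. Consequently, $\int x^{(1)}S\bigl(F(x^{(2)})\bigr)=\tr(\kappa F)$ for every linear map $F:\B\to\B$.
\end{lema}

\begin{proof}
Clearly $\theta(1)=1$. Let $y\in V[a]$ and $b\in\B[k]$. Denote by $h$ the $G$-degree of $x^{(2)}$ in each term. Applying $\Delta$ to $\xtop y=0$ gives
\[
\sum x^{(1)}(h\cdot y)\ot x^{(2)}+\sum x^{(1)}\ot x^{(2)}y=0 .
\]
Therefore $\theta(b)y=-\sum\int\bigl(x^{(1)}(h\cdot y)b\bigr)x^{(2)}$. If $\xtop$ has $G$-degree $g_0$, then $x^{(1)}(h\cdot y)b$ has $G$-degree $g_0ah^{-1}k$. So only the terms with $h=ka$ contribute. For the same reason, only these terms contribute to $\theta((ka\cdot y)b)$. Hence
\[
\theta(b)\,y=-\theta\bigl((ka\cdot y)\,b\bigr).
\]
We apply this identity to $S(b)$ and $\kappa(y)=a^{-1}\cdot y$. Since $S(by)=-(k\cdot y)S(b)$, we obtain $\theta S(by)=\theta S(b)\,\kappa(y)$. The first claim follows by induction on the degree.

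Thus $\kappa F$ is the map $b\mapsto\int\bigl(x^{(1)}SF(b)\bigr)x^{(2)}$, and taking its trace gives the second claim.
\end{proof}

\begin{prop}\label{prop:top}
The map $\phi$ acts on $\xtop\ot\lambda\ot R$ as multiplication by $f_\lambda(t)$.
\end{prop}

\begin{proof}
The $\D(G)$-module $\xtop\ot\lambda$ is simple, so $\phi$ acts by an element of $R$. We find this element by taking the trace on $\xtop\ot\lambda[g]$. In \eqref{eq:phi}, only the terms with $h\in C_g$ contribute. Let $p_{n,h}$ be the projection of $\B$ onto $\B^n[h]$. The trace is
\[
\sum_n\sum_{h\in C_g}t^n\tr\varrho(h)\int x^{(1)}S\bigl(g\cdot p_{n,h}(x^{(2)})\bigr).
\]
By Lemma \ref{le:trace}, this equals $\dim\varrho\cdot f_\lambda(t)$.
\end{proof}

\subsection{Duality}

\begin{prop}\label{prop:dual}
Let $d=d_\lambda$ and $\lambda'=(\xtop\ot\lambda)^*$.
\begin{enumerate}
\item[(i)] $\fJ^d(\lambda)\neq0$ and $\fJ^{d+1}(\lambda)=0$.
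\item[(ii)] There is an isomorphism of $\D$-modules $\fM(\lambda')\simeq\fM(\lambda)^*$ that takes $\fJ^k(\lambda')$ to the annihilator of $\fJ^{d+1-k}(\lambda)$, for $0\le k\le d+1$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $\phi$ is bijective on $\fM(\lambda\ot\C((s)))$. By a \emph{lattice} we mean a full $\cO$-lattice in this space that is also a submodule. Put $\fN=\phi^{-1}(\B\ot\lambda\ot\cO)$. By Lemma \ref{le:largest}, it is the largest lattice with lowest component $\lambda\ot\cO$. Moreover, $\fJ^k$ is the image of $\fM_\cO\cap s^k\fN$.

By Proposition \ref{prop:top}, the top component of $\fN$ is $\fN_{top}=\xtop\ot\lambda\ot s^{-d}\cO$. As a $\B$-comodule, $\fN$ is isomorphic to $\B\ot\lambda\ot\cO$. The comodule $\B$ is generated by $\xtop$, because $\theta$ is surjective by Lemma \ref{le:trace}. Therefore $\fN$ is also the \emph{smallest} lattice with top component $\fN_{top}$.

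It follows that $\fN\subseteq s^{-d}\fM_\cO$, so $\fJ^{d+1}=0$. Since $\xtop\ot\lambda\subseteq\fJ^d$, this proves (i).

Consider the dual module $\fM_\cO^*=\Hom_\cO(\fM_\cO,\cO)$, with its degrees raised by $n_{top}$. Its lowest component is $\lambda'\ot\cO$, on which $\gamma$ acts by $t^{-1}$. The substitution $t\mapsto t^{-1}$ is an automorphism of $\cO$ that preserves every ideal. So this deformation also defines the Jantzen filtration of $\fM(\lambda')$.

The induced map $\fM(\lambda'\ot\cO)\to\fM_\cO^*$ is onto modulo $s$, because every non-zero submodule of $\fM(\lambda)$ meets the top component. Both sides have the same rank, so it is an isomorphism.

Let $\fN'$ be the analogue of $\fN$ for this module. Dualizing the minimality of $\fN$, we see that the dual lattice $\fN^*$ is the largest lattice with lowest component $\lambda'\ot s^d\cO$. Thus $\fN^*=s^d\fN'$.

Choose a basis $\{m_i\}$ of $\fM_\cO$ such that $\{s^{-e_i}m_i\}$ is a basis of $\fN$. Then $\{s^{e_i-d}m_i^*\}$ is a basis of $\fN'$. Hence $\fJ^k(\lambda)$ is spanned by the $m_i$ with $e_i\ge k$, and $\fJ^k(\lambda')$ is spanned by the $m_i^*$ with $e_i\le d-k$. This proves (ii).
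\end{proof}

Since $\fJ^1$ is the maximal submodule, we can already put the simplicity criterion of \cite{PV} in closed form.

\begin{cor}\label{cor:simple}
The Verma module of weight $M(g,\varrho)$ is simple if and only if
\[
\sum_{h\in C_g}\tr\varrho(h)\,\tr\bigl(g\kappa\mid\B[h]\bigr)\neq0 .
\]
\end{cor}

\section{The Loewy series}\label{sec:L}

\subsection{From modules to perverse sheaves}\label{ss:A}
Let $X$ be a finite-dimensional module in non-negative degrees. Its tensor algebra, with $X$ primitive, is a Hopf algebra in the category of modules. The bosonization
\[
A(X)=T(X)\#\B
\]
is a Hopf algebra in ${}^{\tG}_{\tG}\mathcal{YD}$ \cite[\S3.8]{HS}. We make it a connected graded bialgebra by placing $\B^i$ in degree $i$ and $X_i$ in degree $i+1$.

It has a second grading, by the number of factors from $X$. We call \emph{linear} the part of degree one for this grading, both in $A(X)$ and in its tensor powers.

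The linear part of $A(X)$ is the $\B$-bimodule $X\ot\B$. It is free as a right module, and its quotient by the right action of the augmentation ideal is the left $\B$-module $X$. For $x\in X$ we have $\Delta(x)=x\ot1+x_{[-1]}\ot x_{[0]}$. So the component of $\Delta(xb)$ in $(X\ot\B)\ot\B$ is $xb^{(1)}\ot b^{(2)}$. Two facts follow:
\begin{equation}\label{eq:prim}
\begin{gathered}
\text{the linear primitive elements of $A(X)$ form the space }\Sing X;\\
\text{the linear part of $A(X)$ modulo products is }X/VX .
\end{gathered}
\end{equation}

For $n\ge0$ and $\nu\in\Lambda$ we define a functor on $\mathbf P_{n+1}$ by
\[
E_n^\nu(X)(\alpha)=\Hom_{\D(G)}\Bigl(\nu,\ \text{linear part of }A(X)_{\alpha_1}\ot\cdots\ot A(X)_{\alpha_r}\Bigr).
\]
Here the $\D(G)$-module structure is obtained by forgetting $\gamma$. Let $\cE_n^\nu(X)$ be the corresponding perverse sheaf on $\Sym^{n+1}\C$. We also put
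\[
T_j^{n,\nu}(X)=\Hom_{\D(G)}\bigl(\nu,\Tor_j^\B(\C,X)_n\bigr).
\]

\begin{lema}\label{le:dict}
\begin{enumerate}
\item[(i)] The functor $\cE_n^\nu$ is exact.
\item[(ii)] There is a natural isomorphism $H^{-1-j}\bigl(\cE_n^\nu(X)_o\bigr)\simeq T_j^{n,\nu}(X)$.
\item[(iii)] $\cE_n^\nu(\fL(U))$ is the intermediate extension of its restriction to $\Conf_{n+1}$.
\item[(iv)] Suppose that $\gamma$ acts trivially on $X$ and that all the $\cE_n^\nu(X)$ are semisimple. Then $X$ is a semisimple $\D$-module.
\end{enumerate}
\end{lema}

\begin{proof}
(i) Each linear part is a direct sum of tensor products of one component of $X$ with components of $\B$.

(ii) The linear part of the bar complex of $A(X)$ is the two-sided bar complex of the $\B$-bimodule $X\ot\B$, shifted by one. It computes
\[
\C\ot^{\mathbf L}_\B(X\ot\B)\ot^{\mathbf L}_\B\C=\C\ot_\B^{\mathbf L}X .
\]
Now apply (K2).

(iii) Let $X=\fL(U)$ and $E=E^\nu_n(X)$. The action of $\B$ on $X$ is the adjoint action in $A(X)$. Hence $A(X)$ is generated by $A(X)_1=V\oplus U$, and all the iterated multiplications $E(1,\dots,1)\to E(\alpha)$ are onto.

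The iterated comultiplications $E(\alpha)\to E(1,\dots,1)$ are injective. On $\B$ this is the defining property of a Nichols algebra. On the linear part of $A(X)$, a non-zero element of minimal degree in the kernel would be primitive. By \eqref{eq:prim}, it would be a singular vector of positive degree, and $\fL(U)$ has none.

So $E$ has no non-zero subfunctor or quotient that vanishes at $(1,\dots,1)$. By (K1), $\cE_n^\nu(X)$ has no non-zero subobject or quotient supported off $\Conf_{n+1}$.

(iv) Let $E=E_n^\nu(X)$. Its largest subfunctor concentrated at the one-part composition $(n+1)$ consists of the primitive elements. Its largest quotient concentrated there is $E(n+1)$ modulo products. Since $E$ is semisimple, the former maps isomorphically onto the latter. By \eqref{eq:prim}, this gives
\[
X=\Sing X\oplus VX .
\]
In particular, $\Sing X$ generates $X$. So $X$ is a quotient of a direct sum of shifted Verma modules. The image of the sum of their maximal submodules is a graded submodule contained in $VX$. It has no non-zero singular vector, so it is zero. Thus $X$ is a quotient of a semisimple module.
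\end{proof}

\subsection{The Jantzen filtration as a weight filtration}
Fix $\lambda,\nu\in\Lambda$ and $n\ge1$. Abbreviate $\fM=\fM(\lambda)$, $\cE=\cE_n^\nu$ and $T_j=T_j^{n,\nu}$. On $Y=\Sym^n\C\times\C$ consider
\[
\pi:Y\to\Sym^{n+1}\C,\quad\pi(P,y)=P(x)(x-y),\qquad\text{and}\qquad r(P,y)=P(y).
\]
The map $\pi$ is finite. Translating the roots of $P$ by $-y$ identifies $Y^\circ=\pi^{-1}(\Conf_{n+1})$ with $\Conf_n^\times\times\C$. Thus $\cL_n^{\lambda\nu}$ defines a local system on $Y^\circ$. Let $\cF$ be the intermediate extension of $\cL_n^{\lambda\nu}[n+1]$ to $\{r\neq0\}$. It is pure of Hodge weight $n+1$. Let $\jmath:\{r\ne0\}\to Y$ be the inclusion.

\begin{prop}\label{prop:weights}
There is an isomorphism $\cE(\fM)\simeq\pi_*\jmath_!\cF$ that takes $\cE(\fJ^k)$ to $W_{n+1-k}$ for every $k\ge0$. Moreover,
\begin{equation}\label{eq:IH}
T_j(\fL(\lambda))\simeq IH^{n-j}\bigl(\Sym^n\C,\cL_n^{\lambda\nu}\bigr).
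\end{equation}
\end{prop}

\begin{proof}
As a representation of $\mathbb B_{n+1}$, the linear part of $(V\oplus U_k)^{\ot(n+1)}$ is induced from the representation $V^{\ot n}\ot U_k$ of $\mathbb B_{n,1}$.

On $V^{\ot n}\ot U_k=(V^{\ot n}\ot\lambda)\ot\cO/s^k$, the generators $\sigma_i$ with $i<n$ act only on the first factor. The generator $\sigma_n^2$ acts by $c^2\ot(1+s)$, because the degree of an element of $V$ contains $\gamma$ exactly once. On the other hand, the map $r_*:\mathbb B_{n,1}\to\pi_1(\C^\times)=\Z$ sends $\sigma_i$ to $0$ and $\sigma_n^2$ to $1$.

By (K1), the restriction of $\cE(\fL(U_k))$ to $\Conf_{n+1}$ is therefore $\pi_*(\cL_n^{\lambda\nu}\ot r^*\cU_k)[n+1]$. The local system $r^*\cU_k$ is defined on all of $\{r\neq0\}$, so tensoring with it commutes with intermediate extension from $Y^\circ$ to $\{r\ne0\}$. Lemma \ref{le:dict}(iii) and (W1) give
\begin{equation}\label{eq:IC}
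\cE(\fL(U_k))\simeq\pi_*\jmath_{!*}(\cF\ot r^*\cU_k).
\end{equation}

A morphism between intermediate extensions is determined on the open stratum. So these isomorphisms commute with $s$ and with the reductions from $k+1$ to $k$. We take the cokernel of $s$ on both sides. By \eqref{eq:quot}, Lemma \ref{le:dict}(i) and (W3), we obtain compatible isomorphisms
\[
\cE(\fM/\fJ^k)\simeq\pi_*\bigl(\jmath_!\cF/W_{n+1-k}\,\jmath_!\cF\bigr),\qquad k\ge1 .
\]
Both filtrations vanish for large $k$, and the first claim follows.

For $k=1$, formula \eqref{eq:IC}, Lemma \ref{le:dict}(ii) and (W2) give
\[
T_j(\fL(\lambda))\simeq H^{-1-j}(Y,\jmath_{!*}\cF)=IH^{n-j}(Y,\cL_n^{\lambda\nu}).
\]
After the translation above, the local system is pulled back from the first factor of $Y\simeq\Sym^n\C\times\C$. This proves \eqref{eq:IH}.
\end{proof}

Let $0\le a<b$. By the proposition, $\cE(\fJ^a/\fJ^b)$ has Hodge weights in $[n+2-b,\,n+1-a]$. Lemma \ref{le:dict}(ii) and (W2) then show that
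\begin{equation}\label{eq:bounds}
T_j(\fJ^a/\fJ^b)\ \text{ has Hodge weights in }\ [\,n+1-b-j,\ n-a-j\,].
\end{equation}
The long exact sequences of stalks relating these spaces are sequences of mixed Hodge structures. Finally, $\fM$ is free over $\B$ on generators of degree $0$, so
\begin{equation}\label{eq:free}
T_j(\fM)=0\qquad\text{for all }j\text{ and all }n\ge1 .
\end{equation}

\subsection{The main theorems}

\begin{thm}\label{thm:main}
For every weight $\lambda$, the Verma module $\fM(\lambda)$ is rigid of Loewy length $d_\lambda+1$, and
\[
\rad^k\fM(\lambda)=\fJ^k(\lambda)=\soc^{\,d_\lambda+1-k}\fM(\lambda),\qquad0\le k\le d_\lambda+1 .
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:weights}, $\cE_n^\nu(\fJ^k/\fJ^{k+1})$ is pure for $n\ge1$, and hence semisimple. For $n=0$ it is a constant sheaf on $\C$. By Lemma \ref{le:dict}(iv), the layer $\fJ^k/\fJ^{k+1}$ is semisimple. That is, $\rad\fJ^k\subseteq\fJ^{k+1}$.

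We claim that
\begin{equation}\label{eq:claim}
\fJ^{k+1}\subseteq V\fJ^k .
\end{equation}
This is clear for $k=0$, so let $k\ge1$. Since $\Tor_0^\B(\C,X)=X/VX$ and $\fJ^{k+1}$ lies in positive degrees, it suffices to show that $T_0(\fJ^{k+1})\to T_0(\fJ^k)$ vanishes for all $n\ge1$ and all $\nu$.

By \eqref{eq:bounds}, the source has Hodge weights at most $n-k-1$. By \eqref{eq:free}, the target is isomorphic to $T_1(\fM/\fJ^k)$. By \eqref{eq:bounds} again, this has Hodge weights at least $n-k$. So the map is zero, and \eqref{eq:claim} holds.

Let $\psi$ be a graded map from $\fJ^k$ to a graded simple module $L$. By \eqref{eq:claim}, the submodule $\psi(\fJ^{k+1})$ lies in $VL\neq L$, so it is zero. Hence $\fJ^{k+1}=\rad\fJ^k$. Therefore $\fJ^k=\rad^k\fM(\lambda)$ for all $k$ and all $\lambda$. The Loewy length is $d_\lambda+1$ by Proposition \ref{prop:dual}(i).

Finally, $\soc^{\,i}\fM(\lambda)$ is the annihilator of $\rad^i\bigl(\fM(\lambda)^*\bigr)=\fJ^i(\lambda')$. By Proposition \ref{prop:dual}(ii), this annihilator is $\fJ^{d_\lambda+1-i}(\lambda)$.
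\end{proof}

To describe the layers, we introduce two matrices indexed by $\Lambda$:
\begin{align*}
D_{\lambda\mu}(v,z)&=\sum_{k,m\ge0}\bigl[\rad^k\fM(\lambda)/\rad^{k+1}\fM(\lambda):\fL(\mu)\langle m\rangle\bigr]\,v^kz^m,\\
P_{\lambda\nu}(v,z)&=\sum_{n,j\ge0}\dim IH^{n-j}\bigl(\Sym^n\C,\cL_n^{\lambda\nu}\bigr)\,v^jz^n .
\end{align*}
Their entries lie in $\Z[v][[z]]$. The matrix $P$ is defined only in terms of the braid group representations on the spaces $V^{\ot n}\ot\lambda$.

\begin{thm}\label{thm:KL}
We have $D(v,z)=P(-v,z)^{-1}$. In particular, for every weight $\lambda$,
\[
\ch\fL(\lambda)=\sum_{\nu\in\Lambda}P_{\lambda\nu}(-1,z)\,\ch\fM(\nu).
\]
\end{thm}

\begin{proof}
Both matrices are the identity at $z=0$. Fix $n\ge1$ and $\nu$. By \eqref{eq:bounds}, the space $T_j(\fJ^k/\fJ^{k+1})$ is pure of Hodge weight $n-k-j$. The Euler characteristic of a fixed graded piece for $W_\bullet$ is additive in long exact sequences. So \eqref{eq:free} implies, for each $i\geq0$, that
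\[
\sum_{k+j=i}(-1)^j\dim T_j^{n,\nu}(\fJ^k/\fJ^{k+1})=0 .
\]
By Theorem \ref{thm:main}, $\fJ^k/\fJ^{k+1}$ is a direct sum of modules $\fL(\mu)\langle m\rangle$, with the multiplicities recorded in $D$. By \eqref{eq:IH}, the dimension of $T_j^{n,\nu}(\fL(\mu)\langle m\rangle)=T_j^{n-m,\nu}(\fL(\mu))$ is the coefficient of $v^jz^{n-m}$ in $P_{\mu\nu}$. This is also true, trivially, for $m\ge n$.

Hence the sum above is the coefficient of $v^iz^n$ in $\sum_\mu D_{\lambda\mu}(v,z)P_{\mu\nu}(-v,z)$. This proves the first claim. The second follows by inverting the relation $\ch\fM(\lambda)=\sum_\mu D_{\lambda\mu}(1,z)\ch\fL(\mu)$.
\end{proof}

\section{Applications and examples}\label{sec:appl}

\subsection{Hilbert series}
The next proof does not use perverse sheaves. The link between primitive elements and the full twist appears in \cite{Fa}.

\begin{thm}\label{thm:cyc}
All zeros of $f_\lambda$ are roots of unity. The same holds for the graded trace $\sum_n\tr(g\mid\B^n)t^n$ of any $g\in G$. In particular, the Hilbert series of $\B$ is a product of cyclotomic polynomials.
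\end{thm}

\begin{proof}
Let $f_\lambda(t_0)=0$, so that $t_0\ne0$. Let $U$ be $\lambda$ with $\gamma$ acting by $t_0$, and put $X=\fM(U)$. By Proposition \ref{prop:top}, the submodule $\ker\phi$ is non-zero. So $X$ has a singular vector $x\neq0$ of some degree $n\ge1$. By \eqref{eq:prim}, $x$ is primitive in $A(X)$, and hence it is fixed by the square of the antipode.

The Hopf algebra $A(X)$ is a quotient of $T(V\oplus U)$. The antipode acts on $(V\oplus U)^{\ot(n+1)}$ as the half twist, up to sign, so its square acts as the full twist. In the full twist, the strand carrying $U$ links each of the other $n$ strands once. By \S\ref{ss:loc}, it therefore acts on the linear part as $t_0^n$ times an operator of finite order. It has the eigenvalue $1$, so $t_0$ is a root of unity.

Now view $V$ as a Yetter--Drinfeld module over the finite group $G\times\langle\kappa\rangle$, with its degrees in $G$. Let $\lambda$ be the weight given by the element $g\kappa^{-1}$ and the trivial representation of its centralizer. Then
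\[
f_\lambda(t)=\sum_n\sum_{h\in C_g}\tr\bigl(g\mid\B^n[h]\bigr)t^n=\sum_n\tr(g\mid\B^n)\,t^n,
\]
because $g$ moves $\B[h]$ to another component when $h\notin C_g$. For $g=e$ we get the Hilbert series, which is monic with integer coefficients.
\end{proof}

\subsection{Abelian groups}
Let $G$ be abelian. Choose a basis of $V$ with $x_i\in V[g_i]$ and $h\cdot x_i=\chi_i(h)x_i$. The algebra $\B$ has a PBW basis with one generator of multidegree $\beta=(\beta_i)$ and height $N_\beta$ for each positive root $\beta$; see \cite{HS}. For $\lambda=M(g,\varrho)$, put
\[
a_\beta=\prod_i\bigl(\varrho(g_i)\,\chi_i(g)\,\chi_i(g_i)^{-1}\bigr)^{\beta_i},\qquad|\beta|=\sum_i\beta_i .
\]
Then $f_\lambda(t)=\prod_\beta\sum_{m=0}^{N_\beta-1}(a_\beta t^{|\beta|})^m$. So $\fM(\lambda)$ is rigid of Loewy length
\[
1+\#\bigl\{\beta\ :\ a_\beta^{N_\beta}=1,\ a_\beta\neq1\bigr\}.
\]
There is no restriction on the type, on the orders of the roots of unity or on the weight. The case of length $1$ is the criterion of \cite{HY}.

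\subsection{The trivial weight}
If $V$ is simple, then $\kappa$ acts on $V$ by a scalar $q^{-1}$. For the trivial weight, $f_\lambda(t)$ is the Hilbert series of $\B$ evaluated at $t/q$. Write $(m)=1+t+\dots+t^{m-1}$. The following algebras have $q=-1$, and their Hilbert series are known \cite{FK,FG}.
\begin{center}
\begin{tabular}{lrlc}
$\B$ & dimension & Hilbert series & Loewy length\\ \hline
$\mathcal{FK}_3$ & $12$ & $(2)^2(3)$ & $3$\\
tetrahedron & $72$ & $(2)^2(3)(6)$ & $4$\\
$\mathcal{FK}_4$ & $576$ & $(2)^2(3)^2(4)^2$ & $5$\\
$\mathcal{FK}_5$ & $8294400$ & $(4)^4(5)^2(6)^4$ & $9$
\end{tabular}
\end{center}

\subsection{The symmetric group $\mathbb S_3$}
Let $\B=\mathcal{FK}_3$. We use the notation of \cite{PV}: $\sigma$ is a transposition, $\tau$ is a $3$-cycle, $\rho$ is the irreducible representation of dimension $2$, and $\zeta$ is a primitive cube root of $1$. Then
\[
\B^0\simeq\B^4\simeq M(e,+),\qquad\B^1\simeq\B^3\simeq M(\sigma,-),\qquad\B^2\simeq M(\tau,1)\oplus M(\tau,2).
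\]
Formula \eqref{eq:f} gives
\begin{align*}
f_{(e,\pm)}&=(1\mp t)^2(1\mp t+t^2), & f_{(e,\rho)}&=(1-t^2)^2,\\
f_{(\sigma,\pm)}&=(1\pm t)(1\pm t^3), & f_{(\tau,\ell)}&=1-(\zeta^\ell+\zeta^{-\ell})t^2+t^4 .
\end{align*}
Thus the Verma modules of weights $(e,-)$, $(\sigma,+)$, $(\tau,1)$ and $(\tau,2)$ are simple, and the other four are rigid of length $3$. This agrees with the lattices of submodules found in \cite{PV}.

Those lattices also determine $D(v,z)$. In the row of $D(-v,z)^{-1}$ indexed by $(e,+)$, the coefficient of $v^2$ is $z^2$ at each of $(e,+)$, $(e,\rho)$ and $(\tau,0)$, and zero elsewhere. By Theorem \ref{thm:KL} and \eqref{eq:IH}, this should be the character of $\Tor_2^\B(\C,\C)$. It does account for the $1+2+2$ quadratic relations of $\mathcal{FK}_3$.

\begin{thebibliography}{99}\small

\bibitem{AK} N. Abe, M. Kaneda, Loewy structure of $G_1T$-Verma modules of singular highest weights, arXiv:1501.07029.

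\bibitem{AnK} H. H. Andersen, M. Kaneda, Loewy series of modules for the first Frobenius kernel in a reductive algebraic group, Proc. London Math. Soc. 59 (1989).

\bibitem{AHS} N. Andruskiewitsch, I. Heckenberger, H.-J. Schneider, The Nichols algebra of a semisimple Yetter--Drinfeld module, Amer. J. Math. 132 (2010).

\bibitem{Ba} D. Barbasch, Filtrations on Verma modules, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem{BB} A. Beilinson, J. Bernstein, A proof of Jantzen conjectures, Adv. Soviet Math. 16 (1993).

\bibitem{BT} G. Bellamy, U. Thiel, Highest weight theory for finite-dimensional graded algebras with triangular decomposition, Adv. Math. 330 (2018).

\bibitem{BFS} R. Bezrukavnikov, M. Finkelberg, V. Schechtman, Factorizable sheaves and quantum groups, Lecture Notes in Math. 1691, Springer, 1998.

\bibitem{Ch} K. Chang, Hurwitz spaces, Nichols algebras, and Igusa zeta functions, arXiv:2306.10446.

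\bibitem{DV} D. Davis, K. Vilonen, Unitary representations of real groups and localization theory for Hodge modules, arXiv:2309.13215.

\bibitem{Fa} X. Fang, On defining ideals and differential algebras of Nichols algebras, J. Algebra 346 (2011).

\bibitem{FG} J. D. Ferreira, A. Garc\'ia Iglesias, On the structure of simple and Verma modules for the tetrahedron small quantum group, arXiv:2612.00259.

\bibitem{FK} S. Fomin, A. N. Kirillov, Quadratic algebras, Dunkl elements, and Schubert calculus, Progr. Math. 172 (1999).

\bibitem{GV} G. A. Garc\'ia, C. Vay, Simple modules of small quantum groups at dihedral groups, Doc. Math. 29 (2024).

\bibitem{GG} R. Gordon, E. L. Green, Graded Artin algebras, J. Algebra 76 (1982).

\bibitem{HLV} I. Heckenberger, A. Lochmann, L. Vendramin, Nichols algebras with many cubic relations, arXiv:1212.4330.

\bibitem{HS} I. Heckenberger, H.-J. Schneider, Hopf algebras and root systems, Math. Surveys Monogr. 247, AMS, 2020.

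\bibitem{HY} I. Heckenberger, H. Yamane, Drinfel'd doubles and Shapovalov determinants, arXiv:0810.1621.

\bibitem{HN} R. R. Holmes, D. K. Nakano, Brauer-type reciprocity for a class of graded associative algebras, J. Algebra 144 (1991).

\bibitem{Ir} R. S. Irving, The socle filtration of a Verma module, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem{KS1} M. Kapranov, V. Schechtman, Shuffle algebras and perverse sheaves, arXiv:1904.09325.

\bibitem{KS2} M. Kapranov, V. Schechtman, PROBs and perverse sheaves I. Symmetric products, arXiv:2102.13321.

\bibitem{KS3} M. Kapranov, V. Schechtman, Parabolic induction and perverse sheaves on $W\backslash\mathfrak h$, Adv. Math. (2022).

\bibitem{KR} L. Krop, D. E. Radford, Simple modules for the Drinfel'd double of a class of Hopf algebras, AMS/IP Stud. Adv. Math. 37 (2006).

\bibitem{LL} S. Lentner, A. Lochmann, Factorization of graded traces on Nichols algebras, arXiv:1403.4287.

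\bibitem{PV} B. Pogorelsky, C. Vay, Verma and simple modules for quantum groups at non-abelian groups, Adv. Math. 301 (2016), arXiv:1409.0438.

\bibitem{Ra} D. E. Radford, The trace function and Hopf algebras, J. Algebra 163 (1994).

\bibitem{Sa} M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988); Mixed Hodge modules, Publ. RIMS 26 (1990).

\bibitem{Va} C. Vay, On Hopf algebras with triangular decomposition, arXiv:1808.03799.

\bibitem{Wo} K. Wolf, Yetter--Drinfeld modules over Nichols systems and their reflections, arXiv:2112.12479.

\end{thebibliography}

\end{document}
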